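\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TP}{\mathsf{Turnpike}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Turnpike Reconstruction is in Randomized Polynomial Time and in coNP}
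\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The turnpike problem, also called the partial digest problem, asks for $n$ points on a line whose pairwise distances form a given multiset.
In this paper, we give a randomized algorithm that finds all solutions in time polynomial in $n$ and in the bit length of the distances.
The earlier algorithms are exponential either in $n$ or in that bit length.
We also show that the decision problem lies in $\coNP$, so it is not NP-hard unless $\NP=\coNP$.
The algorithm uses only classical tools.
The $\coNP$ bound uses the recent zero-free half-plane of Cureton--Thorner and the prime-ideal estimate of Frei--Sofos--Widmer.
\end{abstract}

\section{Introduction}
Recovering a point set from its unlabeled distances is a basic inverse problem.
It appeared in X-ray crystallography \cite{Patterson}, and later in computational geometry and in the restriction mapping of DNA \cite{SSL}.
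We study the one-dimensional case.

\begin{quote}
\noindent\textbf{Problem $\TP$.}
\emph{Given a multiset $\mathcal D$ of $\binom n2$ positive integers in binary, $n\ge2$, decide whether there is a set $A$ of $n$ real numbers whose multiset of pairwise distances is $\mathcal D$.}
\end{quote}

We normalize $\min A=0$ and call such a set a \emph{solution}. Its nonzero elements belong to $\mathcal D$, so $\TP\in\NP$.
Let $N=\max\mathcal D$ and $L=n+\lceil\log_2N\rceil$.
Polynomial time means time polynomial in $L$.

Rosenblatt and Seymour \cite{RS} described sets with equal distances through factorizations of a generating polynomial $P$ of degree $2N$.
Lemke and Werman \cite{LW} applied the LLL algorithm \cite{LLL} to $P$ and solved the problem in time polynomial in $n$ and $N$.
Skiena, Smith and Lemke \cite{SSL} gave a backtracking algorithm with $O(2^nn\log n)$ operations and showed that the number of solutions is polynomial in $n$.
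Zhang \cite{Zhang} found inputs on which backtracking takes exponential time.
Daki\'c \cite{Dakic} solved several classes of inputs by semidefinite programming.
Variants with missing, extra or inexact distances are NP-hard \cite{CEP}.
For the exact problem, neither a polynomial-time algorithm nor an NP-hardness proof has been known \cite{SSL,Dakic,CEP}.

The factorization method cannot be made polynomial by writing the factors sparsely.
\begin{example}
Let $q$ be an odd prime and $\mathcal D=\{q\}$. The input has $O(\log q)$ bits, and $P=(x^q+1)^2$.
The irreducible factor $(x^q+1)/(x+1)$ has $q$ terms.
\end{example}
Even testing a sparse integer polynomial for irreducibility is coNP-hard, by a recent theorem of Cao, Gao, Huang and Nie \cite{CGHN}.
So an efficient algorithm has to work with the factors of $P$ without computing them.

\subsection{Main Result}
We prove the following result (see Theorems \ref{thm:conp} and \ref{thm:rp}).

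\begin{theorem}\label{thm:main}
$\TP\in\RP\cap\coNP$.
More precisely, there is a randomized polynomial-time algorithm that outputs only solutions, and outputs all of them with probability at least $2/3$.
\end{theorem}

The running time counts bit operations and holds for every input. Rational distances are covered by clearing denominators.
As far as we know, neither inclusion was known before.

\begin{remark}
Membership in $\RP$ does not depend on any zero-free region.
Membership in $\coNP$ depends on the two recent preprints \cite{CT,FSW}, through Theorem \ref{thm:pit}.
We do not obtain a deterministic polynomial-time algorithm.
\end{remark}

\subsection{Method and Sources}
Our starting point is the pair of ideas in \cite{CGHN}.
Their hardness proof controls the equation $FF^*=KK^*$ of Ljunggren \cite{Ljunggren} by separating a sparse polynomial at its gaps.
Their upper bound observes that the fields cut out by a sparse polynomial have many primes of polynomial bit length.
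The turnpike problem is the equation $KK^*=P$ with only $P$ given.
Section \ref{sec:conp} uses such a prime to certify that the equation has no solution. Primes served as certificates in a similar way in \cite{GKO}, under a Riemann hypothesis.
Section \ref{sec:rp} solves the equation one block of terms at a time.

The algorithm borrows Lenstra's gap theorem \cite{Lenstra}, the rounding method of Frank and Tardos \cite{FT}, and zero testing at random conjugates \cite{CK,Blomer}.
It linearizes the choice of factors by logarithmic derivatives, as in van Hoeij's factoring method \cite{vH}.
Fitting a polynomial to sample points and then differentiating it is the idea of generalized principal component analysis \cite{VMS}.
The new steps are Proposition \ref{prop:label}, which turns approximate residues into exact ones, and Lemma \ref{lem:ascent}, which locates a hidden cyclotomic pole.

\section{Turnpike Reconstruction is in coNP}\label{sec:conp}
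This section proves the following theorem.

\begin{theorem}\label{thm:conp}
$\TP\in\coNP$.
\end{theorem}

An input is unsolvable exactly when a reciprocal factor of $P$ has odd multiplicity.
We detect such a factor by a root of norm one in a field $\F_{p^2}$, and show that $p$ can be taken with $O(L)$ bits.

\subsection{The polynomial formulation}
For a polynomial $K$ with $K(0)\ne0$, put $K^*=x^{\deg K}K(1/x)$.
Let $\norm K_1$ be the sum of the absolute values of the coefficients.
The Mahler measure $M(K)$ is multiplicative and at most $\norm K_1$.
Put $\theta=x\,d/dx$.
For $\alpha\ne0$, the multiplicity $\ord_\alpha K$ is the least $j$ with $\theta^jK(\alpha)\ne0$.
By the Vandermonde determinant, it is less than the number of terms of $K$.

If $N$ occurs more than once in $\mathcal D$, there is no solution. Assume that it occurs once, and put
\[
 P=nx^N+\sum_{e\in\mathcal D}\bigl(x^{N+e}+x^{N-e}\bigr).
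\]
Then $P$ is monic of degree $2N$, $P^*=P$, and $P(1)=\norm P_1=n^2$.
Let $E$ be the set of exponents of $P$, and let $t=|E|\le n^2$.
A set $A$ of integers with $\min A=0$ is a solution if and only if $K=\sum_{a\in A}x^a$ satisfies $KK^*=P$.
We then call $K$ a solution too. It is supported on $E\cap[0,N]$.

Below, a \emph{factor} means a monic irreducible factor $h$ of $P$, and $\mu_h$ is its multiplicity.
We have $h(0)=\pm1$, and $\tilde h=h(0)h^*$ is a factor with the same multiplicity.
Call $h$ \emph{reciprocal} if $\tilde h=h$. The other factors form pairs $\{h,\tilde h\}$.
The next lemma is essentially in \cite{RS,LW,SSL}.

\begin{lemma}\label{lem:structure}
The solutions are exactly the products $K=\prod_hh^{k_h}$ with integers $k_h\ge0$ such that $k_h+k_{\tilde h}=\mu_h$.
Thus a solution exists if and only if every reciprocal factor has even multiplicity.
Moreover,
\begin{equation}\label{eq:few}
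 \prod_{\{h,\tilde h\},\ h\ne\tilde h}(\mu_h+1)\le n^3.
\end{equation}
\end{lemma}
\begin{proof}
Every solution has the stated form, by unique factorization.
Conversely, such a product $K=\sum a_ex^e$ has degree $N$ and satisfies $KK^*=\pm P$.
The coefficient of $x^N$ in $KK^*$ is $\sum a_e^2>0$, so the sign is $+$ and $\sum a_e^2=n$.
Also $K(1)^2=n^2$. Choose $\sigma=\pm1$ with $\sigma K(1)=n$.
Then $\sum a_e(a_e-\sigma)=0$, and every summand is nonnegative.
Hence $a_e\in\{0,\sigma\}$, and $\sigma=1$ because $K$ is monic.

By Smyth's theorem \cite{Smyth}, a nonreciprocal factor has $M(h)>1.32$.
Let $s$ be the sum of $\mu_h$ over the pairs. Then $1.32^{2s}\le M(P)\le n^2$, so the product in \eqref{eq:few} is at most $2^s\le n^3$.
\end{proof}

\subsection{Prime ideals of small norm}
For a number field $\mathcal K$, let $D_{\mathcal K}$ be the absolute value of its discriminant, and let $\pi_{\mathcal K}(X)$ count its prime ideals of norm at most $X$.
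Cureton and Thorner \cite[Theorem 1.1]{CT} prove that no Dedekind zeta function vanishes in $\operatorname{Re}s>31/32$.
With \cite[Theorem 1.1]{FSW}, this gives the following estimate, in the form recorded in \cite{CGHN}.

\begin{theorem}\label{thm:pit}
There is an absolute constant $C$ such that, for every number field $\mathcal K$ and every $X>2$,
\[
 |\pi_{\mathcal K}(X)-\Li(X)|\le CX^{31/32}\bigl(32\log D_{\mathcal K}+[\mathcal K:\Q]\log X\bigr).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:conp}}
A \emph{certificate} consists of a prime $p>n^2$, an element $\xi\in\F_{p^2}$ with $\xi^{p+1}=1$, and an odd integer $\mu<t$, such that
\[
 \theta^jP(\xi)=0\quad(j<\mu),\qquad \theta^\mu P(\xi)\ne0.
\]
Since $\mu<p$, this says that $\xi$ is a root of $P\bmod p$ of multiplicity $\mu$.
The field $\F_{p^2}$ is specified by a quadratic nonresidue.
The conditions can be checked in time polynomial in $L$ and $\log p$, by repeated squaring and \cite{AKS}.

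Suppose that $KK^*=P$. Modulo $p$ we have
\[
 \ord_\xi K^*=\ord_{1/\xi}K=\ord_{\xi^p}K=\ord_\xi K.
\]
So $\ord_\xi P$ is even, and no certificate exists.

Now suppose that there is no solution. By Lemma \ref{lem:structure}, some reciprocal factor $h$ has odd multiplicity $\mu$.
We have $h\ne x-1$, since $P(1)\ne0$.
We also have $h\ne x+1$, since $x^{-N}P$ is a polynomial in $x+1/x+2=(x+1)^2/x$.
Let $\alpha$ be a root of $h$. Then $\alpha\mapsto1/\alpha$ defines an automorphism of order two of $\mathcal K=\Q(\alpha)$. Let $\mathcal K_0$ be its fixed field.

Put $Y=2Nn$, and let $P_0$ be the product of the distinct factors of $P$.
Mahler's inequality \cite{Mahler} gives
\[
 \log|\Disc P_0|\le2N\log(2N)+4N\log M(P_0)\le Y^2.
\]
Both fields have degree at most $Y$, and $D_{\mathcal K_0}\le D_{\mathcal K}\le|\Disc P_0|$.
A prime of $\mathcal K_0$ that splits in $\mathcal K$ gives two primes of the same norm.
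So at least $\pi_{\mathcal K_0}(X)-\frac12\pi_{\mathcal K}(X)$ primes of $\mathcal K_0$ of norm at most $X$ do not split.
Among them, at most $Y\sqrt X$ have residue degree greater than one.
At most $3Y^3$ lie above a rational prime that divides $\Disc P_0$ or is at most $n^2$.
By Theorem \ref{thm:pit}, the number of those that remain is at least
\[
 \tfrac12\Li(X)-\tfrac32CX^{31/32}(32Y^2+Y\log X)-Y\sqrt X-3Y^3.
\]
This is positive for $X=(C_1Y)^{100}$, where $C_1$ is a large absolute constant.

Take a remaining prime, of norm $p\le X$. It is unramified in $\mathcal K$, and hence inert.
The prime above it has residue field $\F_{p^2}$, on which $\alpha\mapsto1/\alpha$ induces the Frobenius map.
Thus the residue $\xi$ of $\alpha$ satisfies $\xi^p=1/\xi$.
Since $p\nmid\Disc P_0$, its multiplicity in $P\bmod p$ is $\mu$.
This is a certificate with $O(L)$ bits. \qed

\section{Turnpike Reconstruction is in Randomized Polynomial Time}\label{sec:rp}
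This section proves the following theorem.

\begin{theorem}\label{thm:rp}
There is a randomized polynomial-time algorithm that outputs only solutions, and outputs all solutions with probability at least $2/3$.
\end{theorem}

The algorithm has three stages.
It first samples complex roots of the noncyclotomic factors and finds out which samples belong to the same nonreciprocal factor.
For each choice of the exponents $k_h$, it then computes a linear space of sparse multiples of the noncyclotomic part of $K$.
Finally, it uses the cyclotomic factors to cut this space down to the line through $K$.

We run the algorithm with a clock and check every output. So the analysis may assume that a solution exists.
We identify $\Q^E$ with the space of rational polynomials supported on $E$.
The symbol $\poly$ denotes a quantity bounded by a fixed polynomial in $L$.
The precision parameter $T$ is a polynomial in $L$ that is chosen last. It is much larger than each of the finitely many bounds denoted by $\poly$, and those bounds do not depend on it.
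Put $\eps=2^{-4T}$.

\subsection{Rounding linear forms}
Put $B=2Nn^2$. The following lemma is a form of the decomposition in \cite{FT}.

\begin{lemma}\label{lem:round}
There is an $\ell=\poly$ with the following property.
Given $m\le t+1$, $w\in\Q^m$ and a rational $\delta\ge0$, one can compute in polynomial time linear equations, with integer coefficients of absolute value at most $2^\ell$, whose solution space $V\subseteq\Q^m$ satisfies:
\begin{enumerate}
\item[(a)] $V$ contains every $a\in\Z^m$ with $\norm a_1\le B$ and $|a\cdot w|\le\delta$;
\item[(b)] $|a\cdot w|\le2^{\ell+1}\delta\norm a_1$ for every $a\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $w_1=w$. While $w_i\ne0$, apply simultaneous approximation \cite[Proposition 1.39]{LLL} to $w_i/\norm{w_i}_\infty$.
It gives an integer $1\le q_i\le2^{m^2}(2B)^m\le2^\ell$ and a vector $v_i\in\Z^m$ such that, with $\lambda_i=\norm{w_i}_\infty/q_i$,
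\[
 w_{i+1}=w_i-\lambda_iv_i\quad\text{satisfies}\quad\norm{w_{i+1}}_\infty\le\lambda_i/(2B).
\]
In particular, $\norm{v_i}_\infty\le q_i$ and the $\lambda_i$ decrease.
Zero coordinates stay zero and a largest coordinate becomes zero, so there are at most $m$ steps.
Keep the equations $a\cdot v_i=0$ for which $\lambda_i>2\delta$.

Let $a\in\Z^m$ have $\norm a_1\le B$. If $i$ is the first index with $a\cdot v_i\ne0$, then
$|a\cdot w|\ge\lambda_i-B\norm{w_{i+1}}_\infty\ge\lambda_i/2$. This proves (a).
Let $a\in V$, and let $i$ be the first index that is not kept.
Then $|a\cdot w|=|a\cdot w_i|\le q_i\lambda_i\norm a_1$. If every index is kept, then $a\cdot w=0$. This proves (b).
\end{proof}

Suppose that the coefficients of a complex linear form $\lambda$ are known to within $2^{\poly}\eps$.
To \emph{impose} $\lambda$ is to apply Lemma \ref{lem:round} to its approximate real and imaginary parts, with $\delta$ equal to $B$ times the error bound.
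The resulting space $V$ contains every integer zero of $\lambda$ with $\norm a_1\le B$, and
\begin{equation}\label{eq:impose}
 |\lambda(a)|\le2^{\poly}\eps\norm a_1\qquad(a\in V).
\end{equation}
Every subspace of $\Q^E$ used below is defined by integer equations with coefficients of absolute value at most $2^{2\ell+1}$.
By Cramer's rule, it has a basis of integer vectors of $1$-norm at most $H$, for one fixed $H=2^{\poly}$.
We always use such a basis. The bound $H$ does not depend on $T$ or on the number of equations.

\subsection{Gaps and small values}
By Dobrowolski's theorem \cite{Dobrowolski}, there is an effective absolute constant $c_0>0$ such that every irreducible $h\in\Z[x]$ of degree at most $2N$, other than $\pm x$ and the cyclotomic polynomials, satisfies
\[
 \log M(h)\ge\eta:=c_0/\log^3(6N).
\]
Put $A_0=(2N)^{t+2}n^2$ and $\gamma=\lceil\eta^{-1}\log A_0\rceil=\poly$.

For $1\le d\le2N$, cut $E$ wherever two consecutive elements differ by more than $\gamma d$.
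The pieces are the \emph{blocks at scale $d$}.
Let $Q\in\Q^E$, let $b$ be a block, and let $Q|_b$ be the sum of the terms of $Q$ with exponents in $b$. Put
\[
 Q_{b,j}=x^{-\min b}\,\theta^j(Q|_b).
\]
This is a polynomial of degree at most $t\gamma d$. The next lemma is Lenstra's gap principle \cite{Lenstra}.

\begin{lemma}\label{lem:gap}
Let $\alpha\ne0$ be algebraic of degree at most $d$, and not a root of unity.
Let $Q\in\Z^E$ satisfy $\norm{\theta^jQ}_1\le A_0$.
Then $\theta^jQ(\alpha)=0$ if and only if $Q_{b,j}(\alpha)=0$ for every block $b$ at scale $d$.
\end{lemma}
\begin{proof}
Suppose that $\theta^jQ(\alpha)=0$. Write $\theta^jQ=Q_0+Q_1$, where $Q_0$ has exponents at most $e$, $Q_1$ has exponents at least $e+g$, and $g>\gamma d$.
It suffices to show that $\xi=\alpha^{-e}Q_0(\alpha)=-\alpha^{-e}Q_1(\alpha)$ is zero.
At each place $v$, one of these two expressions gives $|\xi|_v\le c_v\min\{1,|\alpha|_v\}^g$.
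Here $c_v=A_0$ if $v$ is archimedean, and $c_v=1$ otherwise.
If $\xi\ne0$, the product formula bounds the absolute logarithmic height of $\alpha$ by $(\log A_0)/g<\eta/d$.
This contradicts the definition of $\eta$. The converse is clear.
\end{proof}

\begin{lemma}\label{lem:small}
Let $R,Q\in\Z[x]$ be nonzero. The number of distinct roots $\alpha$ of $R$ with $0<|Q(\alpha)|\le2^{-T}$ is at most
\[
 \bigl(\deg R\cdot\log_2\norm Q_1+\deg Q\cdot\log_2M(R)\bigr)/T.
\]
\end{lemma}
\begin{proof}
Let $s$ be this number. Let $R_1$ be the product of the distinct nonconstant irreducible divisors of $R$ that are coprime to $Q$.
The resultant of $R_1$ and $Q$ is a nonzero integer.
Since $|Q(\alpha)|\le\norm Q_1\max\{1,|\alpha|\}^{\deg Q}$, its absolute value is at most $2^{-sT}\norm Q_1^{\deg R}M(R)^{\deg Q}$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $Q\in\C[x]$ have degree $d\ge1$, at most $s$ terms, and $Q(0)\ne0$. Let $Z\ge1$ and $0<\delta\le1$.
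If $|x|\le Z$ and $x$ is at distance at least $\delta$ from every root of $Q$, then
\[
 |Q(x)|\ge|Q(0)|\bigl(\delta/(2Zd^2)\bigr)^s.
\]
For any center and any $0<\sigma\le1$, some circle of radius in $[\sigma/2,\sigma]$ stays at distance at least $\sigma/(5d)$ from every root.
\end{lemma}
\begin{proof}
We may assume that $Q$ has exactly $s$ terms.
Let $q(u)=\prod_e(u-e)$, where $e$ runs over the nonzero exponents of $Q$. Write $q(u)=\sum_{j<s}c_j\binom uj$.
The $c_j$ are finite differences of $q$ at $0$, so $|c_j|\le2^jd^{s-1}$. We have
\[
 q(0)Q(0)=q(\theta)Q=\sum_{j<s}c_jx^jQ^{(j)}(x)/j!.
\]
Now use $|q(0)|\ge1$ and $|Q^{(j)}(x)/j!|\le(d/\delta)^j|Q(x)|$.
For the last assertion, the roots exclude a set of radii of measure at most $2\sigma/5$.
\end{proof}

\subsection{Sampling roots}
A \emph{truncation} of $P$ is the sum of its terms of exponent at most $d$, for some nonzero $d\in E$.
Put $W=4n^2t\gamma$, and write $D(z,r)$ for a closed disc.
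A \emph{draw} chooses a uniformly random truncation $R$, say of degree $d$, and a uniformly random $j\in\Z/d\Z$.
Let $z$ be a dyadic point within $1/d$ of $e^{2\pi ij/d}$, and put $r=(W+5)/d$.

\begin{lemma}\label{lem:draw}
\begin{enumerate}
\item[(a)] In time polynomial in $L$ and $T$, one can compute a list of points of $D(z,5r/4)$.
Each listed point is within $\eps$ of a root of $R$, and each root of $R$ in $D(z,r)$ is within $\eps$ of a listed point.
\item[(b)] Given $R$, any fixed complex number lies in $D(z,2r)$ with probability at most $\poly/d$.
\item[(c)] Each noncyclotomic factor $h$ divides a truncation $R_h$ of degree at most $t\gamma\deg h$.
Let $\mathcal Z$ be any set containing at least three quarters of the roots of $h$.
With probability at least $1/\poly$, a draw has $R=R_h$ and $D(z,r)\cap\mathcal Z\ne\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $D(z,4r)$ we have $|x|\le1+(4W+21)/d$, so $|R(x)|\le2^{\poly}$.
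By Lemma \ref{lem:lower}, each point of $D(z,3r/2)$ is the center of a circle, of radius at most $\eps/2$, on which $|R|\ge2^{-\poly}\eps^t$.
The Taylor series of $R$ at $z$ converges geometrically on $D(z,2r)$.
So we can compute a polynomial $\widehat R\in\Q(i)[x]$, of size polynomial in $L$ and $T$, with $|R-\widehat R|$ smaller than this lower bound on $D(z,2r)$.
By Rouch\'e's theorem, each zero of one of $R,\widehat R$ in $D(z,3r/2)$ is within $\eps/2$ of a zero of the other.
Approximate the zeros of $\widehat R$ to within $\eps/4$ in polynomial time \cite{Pan}, and keep the approximations in $D(z,5r/4)$. This proves (a).

A fixed point lies in $D(z,2r)$ for only $O(W)$ values of $j$. This proves (b).

For (c), let $R_h$ be the part of $P$ in the lowest block at scale $\deg h$. It is divisible by $h$, by Lemma \ref{lem:gap}, and its degree $d$ is at most $t\gamma\deg h$.
Since $h$ is monic with $|h(0)|=1$, its roots satisfy
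\[
 \sum_\alpha\bigl||\alpha|-1\bigr|\le2M(h)\le2n^2.
\]
Thus at most $2n^2d/W\le\frac12\deg h$ roots are farther than $W/d$ from the unit circle.
So at least $\frac14\deg h$ points of $\mathcal Z$ lie in the union of the $d$ possible discs $D(z,r)$.
By Lemma \ref{lem:lower}, $|R|\ge2^{-\poly}$ at some point of each $D(z,r)$.
Jensen's formula on $D(z,4r)$ then shows that $D(z,r)$ contains at most $\poly$ roots.
Hence at least $\deg h/\poly\ge d/\poly$ values of $j$ succeed.
\end{proof}

Let $Q$ be a sparse integer polynomial with $\deg Q\le d\cdot\poly$ and $\norm Q_1\le2^{\poly}$.
Then $Q$ and $Q'$ are bounded by $2^{\poly}$ on $D(z,2r)$.
If a listed point $\beta$ is within $\eps$ of a root $\alpha$, we can therefore compute $Q(\alpha)$ to within $2^{\poly}\eps$, by evaluating $Q(\beta)$ with repeated squaring and rounding.

\subsection{Exact labels for the sampled roots}
Call $F\in\Q^E$ \emph{palindromic} if $x^{2N}F(1/x)=F$.
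Let $\alpha$ be a root of a factor $h$. If some $c\in\Q$ satisfies
\begin{equation}\label{eq:residue}
 \ord_\alpha(F-c\,\theta P)\ge\mu_h,
\end{equation}
we write $c_h(F)=c$. This number is unique, because $\ord_\alpha\theta P=\mu_h-1$.
It does not depend on the choice of $\alpha$, and it is linear in $F$ where it is defined.
Call a solution \emph{extreme} if $k_h\in\{0,\mu_h\}$ for every nonreciprocal $h$.

\begin{lemma}\label{lem:residue}
\begin{enumerate}
\item[(a)] If $F$ is palindromic and $c_h(F)$ is defined, then $c_{\tilde h}(F)=-c_h(F)$.
\item[(b)] For a solution $K$, the polynomial $F_K=K^*\theta K-K\theta K^*$ is a palindromic element of $\Z^E$.
It has $\norm{F_K}_1\le Nn^2$ and $c_h(F_K)=(k_h-k_{\tilde h})/\mu_h$.
If $K$ is extreme, then $c_h(F_K)\in\{0,1,-1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition \eqref{eq:residue} says that $F/P-c\,\theta P/P$ has no pole at $\alpha$.
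The substitution $x\mapsto1/x$ fixes $F/P$ and sends $\theta P/P$ to $2N-\theta P/P$. This proves (a).

If $K=\sum_{a\in A}x^a$, then $F_K=\sum_{a,a'\in A}(a+a'-N)x^{N+a-a'}$.
This gives the support, the symmetry and the norm.
The formula for $c_h$ follows by comparing residues in $F_K/P=\theta K/K-\theta K^*/K^*$.
\end{proof}

The first stage maintains a \emph{state} $(\Lambda,\mathcal C)$.
Here $\Lambda$ is a space of palindromic polynomials with basis $F_1,\dots,F_m$, and $\mathcal C$ is a finite subset of $\Q^m$.
Let $\mathcal I$ be the space of polynomials in $\Q[X_1,\dots,X_m]$ of degree at most three that vanish on $\mathcal C$. Fix an integer basis of it by Cramer's rule.
Initially $\Lambda$ consists of all palindromic polynomials and $\mathcal C$ is empty.
Whenever $\Lambda$ changes, $\mathcal C$ is emptied.

A \emph{round} makes one draw and treats the listed points $\beta$ in turn. It ends at the first change of state.
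Below, $\alpha$ is a root of $R$ within $\eps$ of $\beta$, and all blocks are at scale $d=\deg R$.

\begin{enumerate}
\item Discard $\beta$ if $\alpha$ is a root of unity or $P(\alpha)\ne0$.
Otherwise find $\mu=\ord_\alpha P$ and a block $b_0$ with $s:=P_{b_0,\mu}(\alpha)\ne0$.
\item On $\Q^E\times\Q$, impose the forms
\[
 \lambda_{b,j}(F,c)=F_{b,j}(\alpha)-cP_{b,j+1}(\alpha)\qquad(\text{all }b,\ j<\mu).
\]
The resulting space $V$ is the graph of a linear functional $\varphi$ on a space $V'\subseteq\Q^E$.
If $\Lambda\not\subseteq V'$, replace $\Lambda$ by $\Lambda\cap V'$.
\item Put $\mathbf c=(\varphi(F_1),\dots,\varphi(F_m))$.
If $f(\mathbf c)\ne0$ for some $f\in\mathcal I$, add $\mathbf c$ to $\mathcal C$.
\item Suppose that some nonzero $\tau\in\Q^m$ satisfies $\tau\cdot\nabla f(\mathbf c)=0$ for all $f\in\mathcal I$.
Choose $w\in\Q^E$ with $F_i\cdot w=\tau_i$ for all $i$.
Apply Lemma \ref{lem:round} to $w$ with $\delta=0$, and intersect $\Lambda$ with the resulting space.
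\item If the state has not changed, record $(\beta,d,\mu,\mathbf c)$.
\end{enumerate}

The space $V'$ is obtained by eliminating $c$ with one equation of $V$. Its equations therefore have coefficients of absolute value at most $2^{2\ell+1}$, and $\mathbf c$ has $\poly$ bits.
Each change lowers $\dim\Lambda$ or $\dim\mathcal I$.
Hence $|\mathcal C|\le(t+1)^3$, the basis of $\mathcal I$ has $\poly$ bits, and there are fewer than $2(t+1)^4$ changes in all.

Put $\kappa=\lceil2\eta^{-1}\log n\rceil$ and $\nu=\kappa+\lceil\log_2(8N^2)\rceil+1$.
The \emph{test polynomials} of a round are the following, for all blocks $b,b_0$, all $0\le j<t$, $1\le\mu<t$, $i\le m$, and all $f$ in the basis of $\mathcal I$:
\begin{gather}
 R(x^p)\ \text{ for the first $\nu$ primes $p$},\qquad P_{b,j},\label{eq:test1}\\
 P_{b_0,\mu}\,(F_i)_{b,j}-(F_i)_{b_0,\mu-1}\,P_{b,j+1},\label{eq:test2}\\
 P_{b_0,\mu}^3\,f\Bigl(\frac{(F_1)_{b_0,\mu-1}}{P_{b_0,\mu}},\dots,\frac{(F_m)_{b_0,\mu-1}}{P_{b_0,\mu}}\Bigr).\label{eq:test3}
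\end{gather}
There are $\poly$ of them. They are integer polynomials of degree at most $d\cdot\poly$ and norm at most $2^{\poly}$.
They depend on $R$ and on the state at the start of the round, but not on the random disc.
Call the round \emph{clean} if no root $\alpha$ of $R$ in $D(z,2r)$ has $0<|Q(\alpha)|\le2^{-T}$ for a test polynomial $Q$.
Lemmas \ref{lem:small} and \ref{lem:draw}(b) show that, whatever the earlier history,
\begin{equation}\label{eq:clean}
 \Pr(\text{the round is not clean})\le\poly/T.
\end{equation}

\begin{proposition}\label{prop:label}
Suppose that all rounds are clean. Then Steps 1 and 2 can be carried out in polynomial time, and the following hold.
\begin{enumerate}
\item[(a)] At all times, $\Lambda$ contains $F_K$ for every extreme solution $K$.
\item[(b)] For each record, $\alpha$ is a root of a noncyclotomic factor $h$, $\mu=\mu_h$, and
\[
 \mathbf c=\bigl(c_h(F_1),\dots,c_h(F_m)\bigr).
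\]
\end{enumerate}
\end{proposition}
\begin{proof}
In a clean round, numerical evaluation decides whether a polynomial in \eqref{eq:test1} vanishes at $\alpha$.
If $\alpha$ is a root of unity, its order $q$ is at most $8N^2$, because its degree is at most $2N$.
Then $R(\alpha^p)=0$ for every prime $p\nmid q$, so more than $\kappa$ of the values $R(\alpha^p)$ vanish.
If $\alpha$ is not a root of unity, the numbers $\alpha^p$ have distinct positive heights, so no two are conjugate.
Since $M(R)\le n^2$, the polynomial $R$ has at most $\kappa$ noncyclotomic irreducible divisors.
Thus at most $\kappa$ of the values vanish. This distinguishes the two cases.

In the second case, Lemma \ref{lem:gap} shows that $\ord_\alpha P$ is the least $j$ for which some $P_{b,j}(\alpha)\ne0$.
This completes Step 1, and it gives $|s|>2^{-T}$.
Since $\lambda_{b_0,\mu-1}(0,1)=-s$, estimate \eqref{eq:impose} shows that $(0,1)\notin V$.
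So $V$ is a graph, as asserted in Step 2.

(a) Fix an extreme solution $K$. We show by induction that $F_K=\sum_ia_iF_i$ lies in $\Lambda$, and that $a\cdot\mathbf c\in\{0,\pm1\}$ for all $\mathbf c\in\mathcal C$.
Let $\alpha$ be a root of $h$.
By Lemmas \ref{lem:residue} and \ref{lem:gap}, the integer vector $(F_K,c_h(F_K))$ is a zero of every $\lambda_{b,j}$.
Its $1$-norm is at most $B$, so it lies in $V$.
Hence $F_K$ survives Step 2, and $a\cdot\mathbf c=\varphi(F_K)\in\{0,\pm1\}$ in Step 3.
In Step 4, the cubic $(a\cdot X)^3-a\cdot X$ belongs to $\mathcal I$. Its derivative in the direction $\tau$ gives
\[
 \bigl(3(a\cdot\mathbf c)^2-1\bigr)(a\cdot\tau)=0.
\]
The first factor is $-1$ or $2$. Hence $F_K\cdot w=a\cdot\tau=0$, and $F_K$ survives Step 4 by Lemma \ref{lem:round}(a).
That step does lower $\dim\Lambda$, by Lemma \ref{lem:round}(b).

(b) Write $\mathbf c=(c_1,\dots,c_m)$ and put $\rho_i=(F_i)_{b_0,\mu-1}(\alpha)/s$.
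Since $(F_i,c_i)\in V$, we have $|\lambda_{b,j}(F_i,c_i)|\le2^{\poly}\eps$. In particular,
\begin{equation}\label{eq:close}
 \norm{\rho-\mathbf c}\le2^{-2T}.
\end{equation}
For $j<\mu$, the value of \eqref{eq:test2} at $\alpha$ is
\[
 s\,\lambda_{b,j}(F_i,c_i)-P_{b,j+1}(\alpha)\,\lambda_{b_0,\mu-1}(F_i,c_i).
\]
Its absolute value is less than $2^{-T}$. The round is clean, so it is zero. Therefore
\begin{equation}\label{eq:prop}
 (F_i)_{b,j}(\alpha)=\rho_iP_{b,j+1}(\alpha)\qquad(\text{all }b,\ j<\mu).
\end{equation}

Let $f$ be in the basis of $\mathcal I$. Step 3 made no change, so $f(\mathbf c)=0$.
By \eqref{eq:close}, the value $s^3f(\rho)$ of \eqref{eq:test3} at $\alpha$ has absolute value less than $2^{-T}$. So $f(\rho)=0$ as well.
Step 4 made no change, so the matrix $J$ with rows $\nabla f(\mathbf c)$ has rank $m$.
Its entries are rational numbers with $\poly$ bits. Hence $\norm{Jv}\ge2^{-\poly}\norm v$ for all $v\in\C^m$.
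Taylor expansion of the equations $f(\rho)-f(\mathbf c)=0$ now gives
\[
 2^{-\poly}\norm{\rho-\mathbf c}\le\norm{J(\rho-\mathbf c)}\le2^{\poly}\norm{\rho-\mathbf c}^2.
\]
Together with \eqref{eq:close}, this forces $\rho=\mathbf c$.
Finally, multiply \eqref{eq:prop} by $\alpha^{\min b}$ and sum over the blocks. We obtain $\ord_\alpha(F_i-c_i\theta P)\ge\mu$, as required.
\end{proof}

\subsection{The noncyclotomic part of a solution}
Let $E_0=E\cap[0,N]$.
For a solution $K$, let $K_{\rm nc}$ be the product of the powers $h^{k_h}$ over the noncyclotomic factors $h$.

\begin{proposition}\label{prop:spaces}
In randomized polynomial time one can compute at most $n^3$ subspaces of $\Q^{E_0}$ such that the following holds with probability at least $9/10$.
Each solution $K$ lies in a listed space all of whose elements are divisible by $K_{\rm nc}$.
\end{proposition}
\begin{proof}
Run $2(t+1)^4$ \emph{epochs} of $S$ rounds each.
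Consider the triples $(h,Q,j)$ in which $h$ is a noncyclotomic factor, $Q\in\Z^{E_0}$ has $\norm Q_1\le H$, $j<t$, and $h\nmid\theta^jQ$.
There are at most $2^{\poly}$ triples.
A draw \emph{detects} a triple if $R=R_h$ and $D(z,r)$ contains a root $\alpha$ of $h$ with
\begin{equation}\label{eq:detect}
 |Q_{b,j}(\alpha)|>2^{-T}\quad\text{for some block }b.
\end{equation}
At scale $\deg R_h$, some $Q_{b,j}$ is not divisible by $h$, and its degree is at most $\poly\cdot\deg h$.
By Lemma \ref{lem:small}, at least three quarters of the roots of $h$ satisfy \eqref{eq:detect}.
By Lemma \ref{lem:draw}(c), a draw detects the triple with probability at least $1/\poly$.
So we can choose $S=\poly$ such that every epoch detects every triple, with probability at least $19/20$.
The number of rounds does not depend on $T$.
By \eqref{eq:clean}, all rounds are clean with probability at least $19/20$ once $T$ is large enough. Assume both events.

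Some epoch has no change of state. Use its records, all of which refer to the same basis of $\Lambda$.
The triples $(h,1,0)$ show that every noncyclotomic factor $h$ occurs in a record.
By Proposition \ref{prop:label}, all records of $h$ carry the same vector $\mathbf c(h)$.
By Lemma \ref{lem:residue}(a), $\mathbf c(\tilde h)=-\mathbf c(h)$. In particular, $\mathbf c(h)=0$ when $h$ is reciprocal.

The vector $\mathbf c(h)$ determines $c_h(F_K)$ for every extreme $K$, since $F_K\in\Lambda$.
For nonreciprocal $h$, this value is $\pm1$, so $\mathbf c(h)\ne0$.
For distinct nonreciprocal factors $h,h'$, some extreme solution has $k_h=\mu_h$ and $k_{h'}=0$, so $\mathbf c(h)\ne\mathbf c(h')$.
Thus the recorded vectors identify the nonreciprocal factors and their pairing exactly.

Enumerate the choices of exponents in Lemma \ref{lem:structure}. Records with $\mathbf c=0$ receive the exponent $\mu/2$.
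There are at most $n^3$ choices, by \eqref{eq:few}.
For each choice, impose on $\Q^{E_0}$ the forms $Q\mapsto Q_{b,j}(\alpha)$, for all records, all blocks at the recorded scale, and all $j<k_h$.
By Lemma \ref{lem:gap}, the resulting space contains the corresponding solution $K$.

Let $Q$ be one of its basis vectors. By \eqref{eq:impose}, every imposed form has absolute value less than $2^{-T}$ at $Q$.
If $h\nmid\theta^jQ$ for some noncyclotomic $h$ and some $j<k_h$, a draw of the epoch detects $(h,Q,j)$, and this contradicts \eqref{eq:detect}.
Hence $h^{k_h}\mid Q$ for every such $h$.
\end{proof}

\subsection{The cyclotomic part of a solution}
A cyclotomic factor may account for an exponentially small fraction of the roots of $P$, so sampling need not find it.
We locate it by climbing a harmonic function.

\begin{lemma}\label{lem:ascent}
Let $G\in\Z[x]$ be nonzero, with at most $t^2$ terms and $\norm G_1\le H^2$.
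Suppose that $x^{2N}G(1/x)=G$, that $G(0)=0$, and that every pole of $g=G/P$ is a root of unity.
Then $g$ has a pole, and one can find the order of some pole as a root of unity, in randomized polynomial time with failure probability at most $1/T$.
\end{lemma}
\begin{proof}
In this proof $T$ is already fixed, so the bounds $\poly$ may depend on it.
The function $g$ is nonzero and vanishes at $\infty$, so it has a pole.
It is holomorphic in the open unit disc.
Since $g(1/x)=g(x)$, it is real on the unit circle away from its poles.
For $|z|<1$, put
\[
 y(z)=1-|z|^2,\qquad u(z)=\operatorname{Im}g(z),\qquad \Psi(z)=|u(z)|/\sqrt{y(z)}.
\]
Let $|x|\le1+1/(2N)$, and let $x$ be at distance at least $\delta$ from the poles, where $\delta\le1/(2N)$.
Apply Lemma \ref{lem:lower} to $P$ on a circle about $x$ of radius at most $\delta/2$. The maximum principle gives
\begin{equation}\label{eq:gbound}
 |g(x)|\le2^{\poly}\delta^{-t}.
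\end{equation}

\emph{A large value is near a pole.}
Put $\sigma=1/(200N^4)$, and suppose that $z$ is at distance at least $\sigma$ from every pole.
By \eqref{eq:gbound} and Cauchy's estimate, $g$ and $g'$ are bounded by $2^{\poly}$ on $D(z,\sigma/4)$.
If $y(z)\ge\sigma/4$, this bounds $\Psi(z)$.
Otherwise $z/|z|$ lies in that disc and $u(z/|z|)=0$, so $|u(z)|\le2^{\poly}y(z)$.
In both cases $\Psi(z)\le2^{\ell_0}$, for a fixed $\ell_0=\poly$.

\emph{A starting point.}
Let $e=\ord_0G$, so that $1\le e\le N$, and put $\rho=1-1/(2N)$.
For $|\omega|=1$, the function $\operatorname{Im}\bigl(G(\rho\omega)\overline{P(\rho\omega)}\bigr)$ is a Laurent polynomial in $\omega$ with at most $2t^3$ terms.
Its extreme exponents are $\pm(2N-e)$, and their coefficients have absolute value at least
\[
 \tfrac12\rho^{2N-e}(1-\rho^{2e})\ge1/(16N).
\]
Choose $\omega$ at random from a sufficiently fine grid on the circle.
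Except with probability $1/(2T)$, it is at distance at least $2^{-\poly}$ from the zeros of this Laurent polynomial.
Lemma \ref{lem:lower} and $|P(\rho\omega)|\le n^2$ then give $\Psi(\rho\omega)\ge2^{-\poly}$.

\emph{An ascent step.}
Given $z$, write $y=y(z)$. For $k\ge3$, consider the points $z_j=z+(y/32)e^{2\pi ij/k}$, $0\le j<k$.
We have $y(z_j)=y(1-s_j)$, where
\[
 s_j=y/1024+\operatorname{Re}\bigl(\bar ze^{2\pi ij/k}\bigr)/16.
\]
Thus $|s_j|\le1/8$, the mean of $s_j$ is $y/1024$, and the mean of $s_j^2$ is at least $|z|^2/512$.
For $|s|\le1/8$ we have $\sqrt{1-s}\le1-s/2-s^2/16$. Since $y+|z|^2=1$, it follows that
\[
 \frac1k\sum_j\sqrt{y(z_j)}\le(1-2^{-13})\sqrt y.
\]
By \eqref{eq:gbound}, $|g|\le2^{\poly}y^{-t}$ on $D(z,y/4)$.
Expanding $g$ at $z$ shows that the mean of the values $u(z_j)$ differs from $u(z)$ by at most $2^{\poly}y^{-t}8^{-k}$. Therefore
\begin{equation}\label{eq:ascent}
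 \max_j\Psi(z_j)\ge\frac{\Psi(z)-2^{\poly}y^{-t-1}8^{-k}}{1-2^{-13}}.
\end{equation}

Choose $I=\poly$ such that $I$ increases by the factor $1+2^{-14}$ take the starting value above $2^{\ell_0}$.
During $I$ steps, $y$ stays above $2^{-\poly}$. So $g$, $g'$ and the gradient of $\Psi$ are bounded by $2^{\poly}$ near all the points used.
By \eqref{eq:ascent}, a polynomial $k$ and a polynomial number of bits suffice to gain the factor $1+2^{-14}$ at each step.
To evaluate $g$ at a point, first move the point by a random amount smaller than the required accuracy.
With high probability it is then at distance at least $2^{-\poly}$ from the roots of $P$.
Lemma \ref{lem:lower} gives $|P|\ge2^{-\poly}$ there, and we can divide.
With sufficiently many random bits, these moves fail with total probability at most $1/(2T)$.

After $I$ steps, $z$ is within $\sigma$ of a pole $e^{2\pi ia/q}$, where $\gcd(a,q)=1$ and $q\le8N^2$.
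Distinct fractions with such denominators differ by at least $1/(64N^4)$.
So continued fractions recover $a/q$ from the argument of $z$.
\end{proof}

\begin{proposition}\label{prop:finish}
Suppose that a space $U$ from Proposition \ref{prop:spaces} contains a solution $K$, and that $K_{\rm nc}$ divides every element of $U$.
Then $K$ can be found in randomized polynomial time, with failure probability at most $\poly/T$.
\end{proposition}
\begin{proof}
If $\dim U=1$, scale its basis vector to have constant term one.
Otherwise choose a nonzero integer polynomial $Q\in U$ with $Q(0)=0$ and $\norm Q_1\le H$.
Put $G=Q(x)\,x^NQ(1/x)$.
It is divisible by $K_{\rm nc}K_{\rm nc}^*$, so every pole of $G/P$ is a root of unity.
Lemma \ref{lem:ascent} gives the order $q$ of a pole.

Let $\zeta$ be any primitive $q$-th root of unity. Since $1/\zeta$ is conjugate to $\zeta$,
\[
 2\ord_\zeta Q=\ord_\zeta G<\ord_\zeta P=2\ord_\zeta K.
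\]
Thus $j=\ord_\zeta Q$ satisfies $\theta^jK(\zeta)=0$ and $\theta^jQ(\zeta)\ne0$. The index $j$ does not depend on $\zeta$.

Choose $\zeta$ uniformly at random. This is done by sampling residues modulo $q$ until one is coprime to $q$.
Apply Lemma \ref{lem:small} to the $q$-th cyclotomic polynomial, whose Mahler measure is one.
It gives $|\theta^jQ(\zeta)|>2^{-T}$, except with probability $\poly/T$.
In that case, numerical evaluation finds $j$.
Impose the form $Q_1\mapsto\theta^jQ_1(\zeta)$, and intersect $U$ with the resulting space.
The new space contains $K$. By \eqref{eq:impose}, it does not contain $Q$.
After at most $t$ repetitions, the dimension is one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rp}}
Compute the spaces of Proposition \ref{prop:spaces}, and run the procedure of Proposition \ref{prop:finish} on each.
Output a polynomial only after checking that its coefficients lie in $\{0,1\}$ and that $KK^*=P$.
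Abandon any computation that exceeds its polynomial time bound.

The quantities $\ell$, $H$, $\gamma$, $W$ and $S$, and the number of rounds, were fixed before $T$.
There are at most $n^3$ solutions.
Hence a sufficiently large polynomial $T$ makes the total failure probability at most $1/10+n^3\cdot\poly/T\le1/3$.
Every step takes a number of bit operations polynomial in $L$ and $T$.
This proves Theorem \ref{thm:rp}. Together with Theorem \ref{thm:conp}, it proves Theorem \ref{thm:main}. \qed

\section{Conclusion}
All solutions of the turnpike problem can be found in randomized polynomial time, and unsolvable inputs have short certificates.
Up to the use of random bits, this answers the complexity question left open in \cite{SSL,Dakic,CEP}.
We have not tried to optimize the exponent of the running time, which is large.
It remains open whether $\TP\in\mathsf P$.
Our method does not cover the beltway problem, in which the points lie on a circle and the equation $KK^*=P$ holds only modulo a binomial.

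\end{document}
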